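# Perfect matching in bipartite planar graphs in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic $O(n)$-time algorithm that finds a perfect matching in a bipartite planar graph or reports that none exists. The best previous bound was $O(n\log n)$. The same method computes a maximum $st$-flow in a directed planar graph with polynomially bounded integer capacities in $O(n\log\log n)$ time. For small integer data, it gives linear time for maximum flow and for shortest paths with negative weights. The main tool detects negative cycles in a dense distance graph in time nearly linear in its number of vertices, answering a question of Karczmarz.

## 1. Introduction

Let $n$ be the number of vertices plus edges. Weights and capacities are integers of absolute value at most $C$. All algorithms are deterministic and run on a word RAM with $\Omega(\log(nC))$-bit words. We assume that $n$ exceeds a large constant and put
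$$q=\lfloor(\log n)^{1/16}\rfloor .$$

**Theorem 1.** In $O(n)$ time one can find a perfect matching in a bipartite planar graph or decide that none exists. More generally, the same bound holds for finding an integral flow with prescribed integer supplies and demands in a planar digraph with capacities at most $2^q$.

Miller and Naor [MN] reduced this problem to planar shortest paths with negative weights. Successive bounds were $O(n^{3/2})$ [MN], $O(n^{4/3}\log n)$ [HKRS], $O(n\log^3 n)$ [FR], $O(n\log^2 n)$ [KMW], $O(n\log^2 n/\log\log n)$ [MW], and finally $O(n\log n)$, due to Karczmarz [Ka]. Theorem 1 is optimal.

**Theorem 2.** A maximum $st$-flow in a directed planar graph can be computed in $O(n)$ time if $C\le 2^q$, and in $O(n\log\log C)$ time otherwise.

The best previous bound was $O(n\log n)$, by Borradaile and Klein [BK]. Faster algorithms were known for undirected graphs [INSW], for unit capacities [EK], and when $s$ and $t$ are close [MNW].

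**Theorem 3.** In a planar digraph one can detect a negative cycle, or else compute single-source distances, in $O(n)$ time if $C\le2^q$, and in $O(n(\log\log C)^2)$ time otherwise. With the algorithm of [NZ] as a subroutine, the second bound becomes $O(n\log\log C)$.

The best previous bounds were $O(n\log(nC))$ [Ka] and, for real weights, $O(n\log n)$ in a recent preprint of Najar and Zabokritskiy [NZ]. Only the last sentence of Theorem 3 depends on that preprint.

These results rest on a theorem that does not involve planarity. A matrix $M$ is *Monge* if
$$M[i,j]+M[i',j']\le M[i,j']+M[i',j]\qquad(i<i',\ j<j').$$
A *block* is a Monge matrix whose rows and columns are labelled by vertices. It represents an arc from each row vertex to each column vertex, weighted by the entry. A single arc is a $1\times1$ block. A *Monge graph* is a union of blocks. Its *size* is its total number of vertices, rows and columns.

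**Theorem 4.** Suppose a Monge graph has size $N$, and each entry can be read in time $\tau$. In $O(\tau N\log^6N\log(NC))$ time one can find a potential that makes all weights nonnegative, or report that there is a negative cycle.

The dense distance graph of an $r$-division has a standard representation as a Monge graph of size $\tilde O(n/\sqrt r)$ [FR, MW]. Karczmarz obtained time $\tilde O((n/\sqrt r)^{3/2}\log C)$ for it and asked for a bound matching Dijkstra's algorithm [Ka, §1.1.1]. Theorem 4 gives $\tilde O((n/\sqrt r)\log C)$.

### Method

We build on the key idea of Mozes, Nussbaum and Weimann [MNW]. If extracted vertices of a Monge heap can be *reactivated*, then algorithms that do not follow Dijkstra's global order can run on a dense distance graph with very small regions. They used this to run the algorithm of [HKRS]. We use it to run Li's padded-decomposition version [Li] of the scaling algorithm of [BNW] (Section 2).

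On regions of polylogarithmic size, the global computation then takes $o(n)$ time and reads few distances. Sections 3 and 4 supply those distances after linear preprocessing. Sections 5 and 6 prove Theorems 1–3. The constants are very large, and we do not optimize them.

### Conventions and cited tools

For a potential $\varphi$, let $w_\varphi(uv)=w(uv)+\varphi(u)-\varphi(v)$. The potential is *feasible* if $w_\varphi\ge0$. Each edge has two opposite *darts*. A *network* is a connected plane graph in which every dart has a weight. We use linear-time planar embedding and triangulation, and the following results.

* **Divisions [KMS].** A simple plane triangulation with $m\ge r$ edges can be covered in $O(m)$ time by $O(m/r)$ connected subgraphs, called *pieces*, with $O(r)$ edges each. The set $\partial R$ of vertices that a piece $R$ shares with other pieces has size $O(\sqrt r)$ and lies on $O(1)$ faces of $R$, its *holes*. If $m<r$, we use a single piece.
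* **Nonnegative shortest paths [HKRS].** Single-source distances in a planar digraph with nonnegative weights take linear time.
* **Face oracles [Kl, CCE].** Given a network with $m$ edges and nonnegative weights, and one of its faces, one can build in $O(m\log m)$ time a *face oracle*. It returns $\operatorname{dist}(u,v)$ in $O(\log m)$ time whenever $u$ or $v$ lies on that face.
* **Maximum flow [BK].** An integral maximum $st$-flow in a planar digraph with $m$ edges takes $O(m\log m)$ time.

To *prepare* a planar digraph for division, we subdivide every edge twice, giving two of the three parts weight zero in both directions. We then triangulate the resulting simple graph. Darts that still have no weight are *artificial*. They will receive weights too large to matter.

Finally, we identify the darts of a connected plane graph $G$ with those of its dual $H$. A flow is an antisymmetric function $f$ on darts, and it respects capacities $c$ if $f\le c$. The circulations of $G$ are exactly the functions $uv\mapsto\varphi(v)-\varphi(u)$, where $uv$ is read as a dart of $H$. Hence:

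> **(D)** A flow $f_0$ can be made to respect $c$ by adding a circulation if and only if $c-f_0$ has a feasible potential in $H$. The potential and the circulation can be computed from each other in linear time.

## 2. Negative weights in Monge graphs

Replace each vertex that labels several rows or columns by a zero-weight directed cycle, with one copy per occurrence. The size remains $O(N)$, and each vertex now labels at most three rows or columns. Call this graph $G$ and its size $N$.

The Monge property is preserved by taking induced subgraphs, reversing all arcs, multiplying by a positive constant, adding a constant, and applying a potential. Let $\ell$ be any weight function obtained in this way.

### 2.1 Monge heaps

The following structure is essentially that of [MNW], which builds on [FR, KMNS].

**Lemma 5.** For $X\subseteq V(G)$, one can maintain a set of *active* vertices in $X$ and a set $S\subseteq X$ with labels $d$, under these operations:

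* activate or deactivate a vertex;
* insert a labelled vertex into $S$, or empty $S$;
* find an arc $uv$, with $u\in S$ and $v$ active, that minimizes $d(u)+\ell(uv)$.

Each operation takes $O(\tau\log^3N)$ amortized time. Initialization costs as much as $O(|X|)$ operations.

*Proof.* Sort the occurrences of the vertices of $X$, and consider one block $M$ restricted to $X$. For any set of columns, the position of the leftmost minimum of row $i$ is nondecreasing in $i$.

Build a balanced tree over the columns. Each node records whether it has an active column. It also stores the threshold row at which the leftmost active minimum passes from its left child to its right child. One descent then finds the minimum of a given row below a given node. So in $O(\tau\log^2N)$ time we can find the active minimum of a row in an interval of columns, or recompute one threshold by binary search. Switching a column on or off affects $O(\log N)$ thresholds.

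The *owner* of a column $j$, active or not, is the first row $i\in S$ minimizing $d(i)+M[i,j]$. Owners are nondecreasing in $j$. We store the intervals of columns with a common owner in a search tree.

When a row is inserted, the new owner of any column is found by one comparison with its old owner. Binary search therefore finds the new row's interval. We delete the intervals it covers and trim at most two others.

Every interval keeps its best active column in a global priority queue. Each operation creates or changes $O(1)$ intervals, and deletions are charged to creations. ∎

With $O(|X|)$ operations we can relax all arcs of $G[X]$: insert all vertices, then repeatedly find the best arc and deactivate its head. Given a feasible potential on $G[X]$, we can also run Dijkstra's algorithm from arbitrary initial labels with $O(|X|)$ operations.

The truncated weights $\ell^+=\max(\ell,0)$ need not be Monge, but we can still run Dijkstra's algorithm for them from a single source. Keep the settled vertices in $S$ and the unsettled ones active. Let $\rho$ be the last label assigned, and let the heap return $uv$ with value $\kappa$. Dijkstra's next label is at least $\max(\rho,\kappa)$, while
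$$d(u)+\ell^+(uv)=\max(d(u),\kappa)\le\max(\rho,\kappa).$$
So it is correct to settle $v$ with label $\max(\rho,\kappa)$.

This search uses $O(1)$ operations per settled vertex. By reactivation, it can be stopped and undone at the same cost.

### 2.2 One scaling step

The recursion in the next lemma follows [Li]. It suits Monge graphs because it uses only induced subgraphs.

**Lemma 6.** Let $W>0$. Suppose that $\ell\ge-W$, and that every closed walk $Q$ satisfies $\ell(Q)\ge W|Q|$, where $|Q|$ counts arcs. Then a feasible potential for $\ell$ can be found in $O(\tau N\log^6N)$ time.

*Proof.* Call $X$ *$h$-shallow* if every simple path $P$ in $G[X]$ with $\ell(P)\le0$ has fewer than $h$ arcs. Subsets inherit this property.

We recursively find a feasible potential on an $h$-shallow set $X$, where $h$ is a power of two. Initially $X=V(G)$ and $N\le h<2N$. If $h=1$ or $|X|\le1$, the zero potential works. Otherwise put
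$$L=\lceil\log N\rceil+2,\qquad \Delta=hW/10,\qquad \delta=\Delta/L^2 .$$

**Merging.** Call a pair $(Y,Z)$ of subsets of $X$ a *split* if every path in $G[Y\cup Z]$ from $Y\setminus Z$ to $Z\setminus Y$ has $\ell^+$-weight greater than $\delta$. Suppose we have feasible potentials on $Y$ and on $Z$. Start with all labels zero, and repeat the following $20L^2+2$ times: run Dijkstra in $G[Y]$, relax all arcs of $G[Y\cup Z]$, run Dijkstra in $G[Z]$, and relax all arcs again.

We claim that the final label of $v$ is the least weight of a path in $G[Y\cup Z]$ ending at $v$. These labels form a feasible potential.

Let $P$ be a simple path attaining this minimum. Then $\ell(P)\le0$, so
$$\ell^+(P)\le \ell(P)+W|P|<hW=10L^2\delta .$$
Cut the vertex sequence of $P$ greedily into maximal runs, each contained in $Y$ or in $Z$. After the first run, the runs start alternately in $Y\setminus Z$ and $Z\setminus Y$. So there are at most $20L^2+2$ runs. Each repetition propagates the labels through at least one more run, which proves the claim.

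**Growing balls.** Let $B(\rho)$ be the out-ball or in-ball of $\ell^+$-radius $\rho$ around a vertex. To *grow from $\rho_0$*, take the first $\rho\in\{\rho_0,\rho_0+\delta,\dots\}$ with
$$|B(\rho+\delta)|\le(1+1/L)\,|B(\rho)| .$$
Call $B(\rho)$ the *core* and $B(\rho+\delta)$ the *hull*. Since $(1+1/L)^{L^2}>N$, we have $\rho+\delta\le\rho_0+\Delta$. The search settles only the vertices of the hull.

**Splitting.** Start with $U^+=U^-=\emptyset$. While both have fewer than $|X|/4$ vertices, pick $s\in X$ outside both. Grow from radius 0 around $s$ an out-ball in $G[X\setminus U^+]$ and an in-ball in $G[X\setminus U^-]$. Use two heaps, and settle vertices alternately in the two searches.

If one search completes a hull of size at most $|X|/2$, undo both searches and add its core to the corresponding set $U^\pm$. The work is proportional to the size of that core. If both hulls exceed $|X|/2$, stop. The loop uses $O(|X|)$ heap operations and ends in one of two ways.

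*Case 1: one set reaches size $|X|/4$.* By symmetry, say it is $U^+$. Let $Y$ be the union of the hulls of its cores, and let $Z=X\setminus U^+$. Then
$$|Y|\le(1+1/L)\tfrac{|X|}4+\tfrac{|X|}2\le\tfrac78|X|,\qquad |Z|\le\tfrac34|X|,\qquad |Y|+|Z|\le(1+1/L)|X| .$$

Consider a path in $G[X]$ of $\ell^+$-weight at most $\delta$ that starts in $U^+$. When the first core meeting this path was grown, the whole path was still present. So the path ends in the hull of that core. Thus $(Y,Z)$ is a split. We recurse on $Y$ and $Z$ with the same $h$, and merge.

*Case 2: both hulls around $s$ exceed $|X|/2$.* Grow from radius $\Delta$ around $s$ in all of $G[X]$, in both directions. This gives cores $A^\pm$ with more than $|X|/2$ vertices and hulls $B^\pm$ of radius at most $2\Delta$. Put
$$X_1=B^+\cap B^-,\qquad X_2=B^+\setminus A^-,\qquad X_3=X\setminus A^+ .$$
The sets $X_2$ and $X_3$ have fewer than $|X|/2$ vertices, and the three sizes sum to at most $(1+2/L)|X|$.

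The set $X_1$ is $h/2$-shallow. Indeed, a path $P$ in it with $\ell(P)\le0$ can be closed through $s$ by a walk of weight at most $4\Delta$. The hypothesis on closed walks then gives $W|P|\le4\Delta<hW/2$.

Recurse on $X_1$ with $h/2$, and on $X_2$ and $X_3$ with $h$. Merge the split $(X_2,X_1)$, whose union is $B^+$. Then merge the split $(B^+,X_3)$.

**Time.** Each recursive call halves $h$ or has at most $7/8$ as many vertices, so the depth is $O(L)$. Each level has total size at most $(1+2/L)^{O(L)}N=O(N)$. A call on $X$ uses $O(L^2|X|)$ heap operations. The total time is $O(\tau NL^6)$. ∎

*Proof of Theorem 4.* Let $\nu=|V(G)|+1$, and first suppose there is no negative cycle. For a power of two $W\ge\nu C$, the zero potential is feasible for $\nu w+W$. If $\varphi$ is feasible for $\nu w+2W$, then $\ell=(\nu w+W)_\varphi$ satisfies the hypotheses of Lemma 6. So $O(\log(NC))$ steps give a feasible potential for $\nu w+1$.

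One run of Dijkstra now gives $D(v)=\min_P(\nu w(P)+|P|)$, taken over paths $P$ ending at $v$. Then $\lfloor D(v)/\nu\rfloor=\min_P w(P)$, which is a feasible potential for $w$.

On an arbitrary input, check every potential as soon as it is computed, by one round of relaxations. Report a negative cycle if a check fails. The time analysis did not use the hypothesis on closed walks, and all numbers remain bounded by $(NC)^{O(1)}$. ∎

## 3. Replacing pieces by Monge graphs

We need only a polynomial saving in size, which allows a simple treatment of multiple holes.

**Lemma 7.** Let $R$ be a piece with nonnegative weights on all darts. There is a Monge graph $E(R)$ of size $O(r^{3/4}\log r)$, on a subset of $V(R)$ containing $\partial R$, such that:

* each arc has the weight of a walk in $R$ with the same endpoints;
* distances between vertices of $\partial R$ are the same as in $R$.

It can be built in $O(r)$ time plus the time for $O(1)$ face oracles on connected subgraphs of $R$. Reading an entry takes at most one oracle query.

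*Proof.* First consider $k$ vertices on one face, ordered by one chosen occurrence of each on its boundary walk. If $a,a',b,b'$ occur in this order, every $a$–$b$ path meets every $a'$–$b'$ path. Exchanging their tails gives
$$\operatorname{dist}(a,b')+\operatorname{dist}(a',b)\le \operatorname{dist}(a,b)+\operatorname{dist}(a',b').$$
So the distances from either half of the sequence to the other form a block, once the columns are reversed. Recursing on the halves represents all distances with size $O(k\log k)$, as in [FR]. Apply this to the boundary vertices of each hole.

For each pair of holes $h,h'$, run breadth-first search from $h$ in the dual of $R$. Let $t=\lceil r^{3/4}\rceil$.

Suppose a shortest dual path from $h$ to $h'$ has at most $t$ edges. Delete these edges from $R$. The graph stays connected. One face now contains the vertices of both holes and all endpoints of deleted edges. Apply the one-face construction to these endpoints together with the boundary vertices on $h$ and $h'$, and add the deleted darts as single arcs. Any path between the two sets of boundary vertices decomposes into deleted darts and paths between chosen vertices, so these distances are preserved.

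Otherwise, for $0\le i<t$, consider the edges that separate the faces at dual distance at most $i$ from the other faces. These $t$ edge sets are disjoint, so one has $O(r^{1/4})$ edges. Let $Z$ be its set of endpoints. A vertex outside $Z$ has all its incident faces on one side, so every path between the two holes meets $Z$. Join each boundary vertex on $h$ or $h'$ to each vertex of $Z$ in both directions, with the distance as weight. This adds $O(r^{3/4})$ arcs. ∎

If a piece has negative weights and a known feasible potential, we apply the lemma to the reduced weights and undo the reduction when reading an entry.

Suppose every piece has a feasible potential, and let $E=\bigcup_R E(R)$. A negative cycle in $E$ expands to a negative closed walk in the original graph. Conversely, let $\varphi$ be feasible for $E$, and define
$$\psi(v)=\min_{u\in\partial R}\bigl(\varphi(u)+\operatorname{dist}_R(u,v)\bigr)\qquad(v\in R).\tag{1}$$
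Then $\psi=\varphi$ on boundary vertices, so $\psi$ is well defined, and it is feasible for the whole graph. In this case $E$ also preserves all distances between boundary vertices.

## 4. Graphs of polylogarithmic size

Building face oracles on pieces of polylogarithmic size by [Kl] would take $O(n\log\log n)$ time in total. This section removes the extra factor.

Call a graph *small* if it has size $q^{O(1)}$ and all its numbers have $O(q)$ bits. In our uses the hidden constants are absolute. A *vector* is a list of $q$ such numbers, and it fits in one word.

Any polynomial-time function on $O(q^{14})$ bits can be tabulated once in $n^{o(1)}$ time. In particular, any fixed polynomial-time operation that produces one word from $O(1)$ vectors takes constant time.

**Lemma 8.** On a small planar digraph of size $m$, each of the following takes $O(m)$ time.

(a) Given $q$ weight functions $w_j$ and $q$ vertex labellings $a_j$, as vectors, decide which $w_j$ have a negative cycle. For the other $j$, compute as vectors all values
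$$D_j(v)=\min_u\bigl(a_j(u)+\operatorname{dist}_{w_j}(u,v)\bigr).$$

(b) Given weights $c\ge0$ and $\chi$, and a number $\lambda_0\ge0$, find the largest integer $\lambda\in[0,\lambda_0]$ such that $c-\lambda\chi$ has no negative cycle.

*Proof.* Prepare the graph, using sufficiently large $O(q)$-bit numbers for the artificial weights and the labels of new vertices. If it has at most $q^{12}$ edges, pack it into a word and look up the answer. Otherwise divide it with $r=q^{12}$. Each piece, with all its vectors, has an $O(q^{14})$-bit description. We form all these descriptions in $O(m)$ time.

For (a), use a table indexed by a description and an index $j$. It reports whether the piece $R$ has a negative cycle under $w_j$. If not, it points to $E(R)$, with all entries stored, and to the values $\min_{u\in R}(a_j(u)+\operatorname{dist}_R(u,v))$ for $v\in\partial R$.

For each $j$, the union $E$ has size $O(m\log q/q^3)$ and is assembled in that time. Theorem 4, followed by Dijkstra from the tabulated labels, detects a negative cycle or gives $D_j$ on all boundary vertices. This takes
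$$O\bigl((m\log q/q^3)\cdot\log^6q\cdot q\bigr)=O(m/q)$$
time. After doing this for all $j$, append the boundary values to each description. A second table gives the vectors at all vertices of the piece.

For (b), the values of $\lambda$ without a negative cycle form an interval containing 0. Index the first table by the description and $\lambda$. Binary search makes $O(q)$ tests, each in $O(m/q)$ time. ∎

**Lemma 9.** For a small network with $m$ edges and nonnegative weights, a face oracle with $O(1)$ query time can be built in $O(m)$ time.

*Proof.* By reversal, it suffices to handle distances from the face. We use divide and conquer with contraction, as in [DKGW], but with $q$ branches and a different contraction rule.

An *instance* is a weakly connected digraph with nonnegative weights and $k$ sources, which stays planar when a new vertex is joined to all sources. We must answer queries for the finite distances from sources.

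**Normalization.** Embed the instance with its sources on the outer face. Give missing reverse darts a large weight. Replace each source by a new pendant source in the outer face, attached by a zero-weight edge. Expand vertices into zero-weight paths so that all degrees are at most three. Let $m$ now denote the number of edges.

We make shortest paths unique as in [EFL]. Send one unit from each bounded face to the outer face along a dual spanning tree. This gives an antisymmetric function $z$ on darts with $|z|\le m$. Its sum around a simple cycle is, up to sign, the number of enclosed faces. With $M=4m^2$, replace $w$ by the positive weights $M^2w+M+z$.

The new weight of a simple path determines both its old weight and its $z$-sum, and new shortest paths are old shortest paths. Two distinct shortest paths with the same ends would contain two internally disjoint subpaths with the same ends and equal weight. These would bound a simple cycle with $z$-sum zero, which is impossible.

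Finally, delete the darts entering the sources. Note that two shortest paths to the same vertex coincide after they first meet.

**Samples.** If $k\le q$, Lemma 8(a) gives all distances. Otherwise choose $q$ evenly spaced *sample* sources and compute their distances $d_a(\cdot)$ by Lemma 8(a). A *gap* $J$ is the set of sources strictly between two cyclically consecutive samples. It has at most $k/q$ elements.

For a non-source vertex $v$, let $p_s(v)$ be the last arc of the shortest path from source $s$ to $v$. Call $v$ *stable* if $p_s(v)$ is the same for all samples $s$. Follow these common arcs backwards from $v$ to the first unstable vertex $x(v)$, possibly $v$ itself. Such a vertex exists, because an arc leaving a source is used by that source only.

Call $v$ *live* for the gap between samples $a$ and $b$ if $p_a(x(v))\ne p_b(x(v))$.

**Claim.** Let $x=x(v)$, and let $a,b,c$ be distinct samples with $p_a(x)=p_b(x)=e\ne p_c(x)$. If $a$ and $b$ separate a source $s$ from $c$ in the cyclic order, then the shortest path from $s$ to $v$ uses $e$.

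To prove this, let $P_a,P_b,P_c,P_s$ be the shortest paths to $v$. The first three pass through $x$. The paths $P_a$ and $P_b$ first meet strictly before $x$. Their prefixes up to this meeting point form a curve $\gamma$ from $a$ to $b$. Any shortest path to $v$ that meets $\gamma$ uses $e$, so $P_c$ avoids $\gamma$. But $P_s\cup P_c$ connects $s$ to $c$, so by planarity it meets $\gamma$. Hence $P_s$ meets $\gamma$ and uses $e$.

The claim has two consequences.

1. If $v$ is not live for the gap $J$ between $a$ and $b$, then $p_s(v)=p_a(v)$ for all $s\in J$. A suitable $c$ exists because $x(v)$ is unstable.
2. The samples that use a given arc into an unstable vertex form a cyclic interval. Since in-degrees are at most three, every vertex is live for at most three gaps.

**Subinstances.** Fix a nonempty gap $J$ between $a$ and $b$. The neighbour of $a$ is live. By consequence 1, so is the neighbour of each source in $J$. For a non-source vertex $u$, let $\rho_J(u)$ be its nearest live ancestor, possibly $u$ itself, in the shortest-path tree of $a$.

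The instance $G_J$ has the live vertices and the sources of $J$, with the arcs leaving those sources. In addition, each arc $uv$ with $v$ live and $u$ not a source gives an arc $\rho_J(u)\to v$ of weight
$$d_a(u)-d_a(\rho_J(u))+w(uv).$$

Every arc of $G_J$ represents a walk of the same weight. By consequence 1, a shortest path from $s\in J$ to a live vertex, cut at its live vertices, is a path of $G_J$. The same consequence gives, for every non-source $v$,
$$\operatorname{dist}(s,v)=\operatorname{dist}_{G_J}(s,\rho_J(v))+d_a(v)-d_a(\rho_J(v)).\tag{2}$$

The graph $G_J$ is weakly connected. It arises by deletions and by contracting arcs not incident to sources, so it is a valid instance. By consequence 2, the graphs $G_J$ have total size $O(m)$.

**Time.** Vector operations identify the arcs $p_a(v)$ for all samples $a$ in $O(1)$ time per vertex. One traversal of the forest of common arcs gives $x(v)$ and the live gaps of every vertex.

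All values $\rho_J(u)$ come from one more call to Lemma 8(a). In the coordinate of $J$, give weight zero to $p_a(v)$ for each non-live $v$, and a large weight to all other arcs. Label each live vertex by its index, and all other vertices by a large number. The result at $u$ is the index of $\rho_J(u)$.

So all the $G_J$ are built in $O(m)$ time, and we recurse on them. Since $k\le q^{O(1)}$, the recursion has constant depth. All instances therefore stay small, and their total size is $O(m)$. A query applies (2) a constant number of times. ∎

## 5. Potentials and perfect matchings

From now on, let $\Lambda=\lceil\log(nC)\rceil$ and $r=\Lambda^{40}$.

**Proposition 10.** In a planar digraph, one can find a feasible potential or detect a negative cycle in $O(n)$ time in either of these cases:

(A) $C\le2^q$.

(B) $C\le n^{O(1)}$, and every edge carries two opposite arcs whose weights sum to a number in $[0,2^{q+1}]$.

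For general $C$, the problem reduces in $O(n\log r)$ time to the same problem on subgraphs of the prepared graph, each of size $O(r)$ and of total size $O(n)$.

*Proof.* Prepare the graph and divide it with parameter $r$. In cases (A) and (B), $r=q^{O(1)}$.

**Step 1: local potentials.** For each piece $R$, find a feasible potential $\varphi_R$ for its non-artificial arcs, stopping if there is a negative cycle. For general $C$, these are the subproblems in the statement. If there is only one piece, we are then done. In case (A), use Lemma 8(a).

In case (B), put $B=2^{q+1}$ and $k=|V(R)|$. Take a rooted spanning forest of the non-artificial edges of $R$, and apply the potential that makes every parent-to-child dart zero. All forest darts now have weight in $[0,B]$. A dart of weight less than $-kB$ would close a negative cycle with a forest path. If there is none, the condition on opposite darts puts all weights in $[-kB,(k+1)B]$, so Lemma 8(a) applies.

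In both cases, the reduced weights of the non-artificial arcs have $O(q)$ bits.

**Step 2: compression.** Give each artificial dart of $R$ the weight that makes its reduced weight equal to $\Omega$. Here $\Omega=(nC)^{O(1)}$ is so large that no simple cycle through an artificial dart is negative. Copies of an artificial dart in different pieces are treated as parallel arcs. Build $E(R)$ by Lemma 7. In general this takes $O(r\log r)$ time per piece.

In cases (A) and (B), we use Lemma 9 and spend $O(r)$ time per piece. The number $\Omega$ has too many bits for that lemma. So we build the oracles with $\Omega'$ in its place, where $\Omega'\le\Omega$ is one plus the sum of the non-artificial reduced weights in $R$. An answer $a\Omega'+b$ with $0\le b<\Omega'$ is converted to $a\Omega+b$. This is exact, since under either weighting a shortest path first minimizes its number of artificial darts.

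**Step 3: the global problem.** The union $E$ has size $O(n\log r/\Lambda^{10})$, and $\tau=O(\log r)$. Theorem 4 solves it in time
$$O(n\log^2r/\Lambda^3)=O(n/\Lambda^2).\tag{3}$$

**Step 4: extension.** Evaluate (1) in each piece by running [HKRS] once per hole on the reduced weights. The source is a new vertex inside the hole. Its arcs to the boundary vertices carry their labels, adjusted by $\varphi_R$ and shifted to be nonnegative. This takes $O(n)$ time in total. ∎

*Proof of Theorem 1.* We use the reduction of [MN]. Make the graph connected by adding edges of capacity zero, and give missing reverse darts capacity zero. The net supplies must sum to zero and have absolute value at most $n2^q$, or there is no solution.

Route the supplies along a spanning tree, ignoring capacities, to get a flow $f_0$. By (D), it remains to find a feasible potential for $c-f_0$ in the dual. These weights are polynomially bounded. Since $f_0$ is antisymmetric, the weights of two opposite darts sum to the sum of their capacities. So case (B) applies, and the resulting flow is integral.

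For matching, direct each edge from left to right with capacity one. Give each left vertex supply one and each right vertex demand one. The integral solutions are exactly the perfect matchings. ∎

*Proof of Theorem 3.* Given a feasible potential, [HKRS] gives the distances. For $C\le2^q$, use case (A).

For $C>2^q$, we have $\log r=O(\log\log C)$. On a planar digraph of size $m$ without negative cycles, a feasible potential takes $O(m\log^2m)$ time by [KMW], or $O(m\log m)$ time by [NZ, Theorem 7.1]. Run either algorithm on each subproblem with a time limit, and check its output. A failure means that there is a negative cycle. ∎

## 6. Maximum flow

We may assume that $G$ is connected and that every dart has a capacity $c\ge0$. Let $H$ be its dual. Let $\pi$ be an $s$–$t$ path with the fewest edges, ignoring directions, and let $p$ be its length. Let $\chi$ be $+1$ on the darts of $\pi$, $-1$ on their reverses, and 0 elsewhere.

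We use the following standard facts [JV, Er]. Every simple cycle of $H$ has $\chi\in\{-1,0,1\}$. The maximum flow value $\lambda^*$ is the least capacity of a simple cycle with $\chi=1$. Hence, for $\lambda\ge0$, the weights $c-\lambda\chi$ have a negative cycle exactly when $\lambda>\lambda^*$.

We will find $\lambda^*$ by binary search on one compressed graph. When $\pi$ is short, its edges can be kept outside the pieces, as in [MNW]. The difficulty is a long path $\pi$.

Put $K=r^2$. If $n\le K^7$, then [BK] already meets the bound of Theorem 2, so assume $n>K^7$.

### 6.1 Thin segments

For $1\le i\le p$, let $V_i$ be the component containing $t$ among the vertices at least $i$ edges away from $s$. Let $\Gamma_i$ be the set of edges leaving $V_i$. Both $V_i$ and its complement are connected, so $\Gamma_i$ is a simple cycle of $H$.

The edges of $\Gamma_i$ join breadth-first levels $i-1$ and $i$. So these cycles are edge-disjoint, and $\Gamma_i$ contains the $i$-th edge of $\pi$. All of them can be found in linear time, by extending one search from $t$ as $i$ decreases.

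For $i<j$, let $S(i,j)$ be the subgraph of $H$ dual to the edges with an endpoint in $V_i\setminus V_j$. It is connected and has two faces bounded by its *rims* $\Gamma_i$ and $\Gamma_j$. The rest of $H$ lies in those two faces. The part of $\pi$ that crosses $S(i,j)$ is a simple dual path between them.

Split $1,\dots,p$ into consecutive groups of $K^6$ indices, ignoring a last incomplete group. Call a group $\{i,\dots,j\}$ *good* if $S(i,j)$ has at most $K^7$ edges. In a good group, choose $i'$ among the first $K^5$ indices and $j'$ among the last $K^5$ so that $|\Gamma_{i'}|,|\Gamma_{j'}|\le K^2$. Call $S(i',j')$ a *segment*.

The segments are edge-disjoint, and there are at most $n/K^6$ of them. At most $n/K^7$ groups are not good. So only $O(n/K)$ edges of $\pi$ lie outside the segments.

For each segment $S$, let $\lambda_S\ge\lambda^*$ be the least capacity of a simple cycle in $S$ with $\chi=1$. It is at most $K^2C$. Compute $\lambda_S$ and a feasible potential $\varphi$ for $c-\lambda_S\chi$ on $S$. If $C\le2^q$, use Lemma 8. Otherwise apply [BK] to the dual of $S$ and use (D). If some $\lambda_S$ is zero, return the zero flow.

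### 6.2 Shortcuts that do not depend on $\lambda$

In a segment $S$, put $g=2c-\lambda_S\chi$. For all rim vertices $u,v$ and each residue $i$ modulo 9, take a $u$–$v$ walk in $S$ that minimizes $g$ subject to $\chi\equiv i\pmod 9$. Record its values $(c,\chi)$ on a new arc $uv$, called a *shortcut*. There are $O(n/K^2)$ shortcuts in total.

To compute them we use a covering graph, in the spirit of [EN]. Its vertex set is $V(S)\times\mathbb Z_9$, and each dart $uv$ gives the darts $(u,i)\to(v,i+\chi(uv))$. This is the nine-fold cyclic cover branched at one point in each rim face. It is therefore a connected plane graph in which the lift of each rim bounds one face.

We have $g_\varphi=c+(c-\lambda_S\chi)_\varphi\ge0$. Give the cover the weights $Mg_\varphi+c$, where $M$ is one more than its total capacity. The distance from $(u,0)$ to $(v,i)$ determines $g$ and $c$ for an optimal walk, and hence also $\chi=(2c-g)/\lambda_S$. Two face oracles give all the shortcuts of $S$.

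**Lemma 11.** Let $Z$ be a simple cycle of $H$ with $\chi(Z)=1$ and $c(Z)=\lambda^*<\lambda_S$. For every maximal subpath $Q$ of $Z$ in $S$, some shortcut has the same endpoints, the same value of $\chi$, and capacity at most $c(Q)$.

*Proof.* The cycle $Z$ is not contained in $S$, so $Q$ joins distinct rim vertices $u$ and $v$. Let $Q'$ be a $u$–$v$ walk in $S$ with $\chi(Q')=\chi(Q)+j$. It suffices to show that $g(Q')>g(Q)$ whenever $|j|\ge9$.

If $j\le-9$, then $g(Q')-g(Q)\ge-2c(Q)+9\lambda_S>0$.

Now let $j\ge9$. We first close $Q$ into a simple cycle $Z_0$. We use at most one further subpath $D$ of $Z$ lying in $S$, and at most one new edge inside each rim face.

* If $u$ and $v$ lie on a common rim, add the edge $vu$ in its face and let $D$ be empty.
* Otherwise $u$ lies only on one rim $\Gamma$, and $v$ lies only on the other rim $\Gamma'$. Follow $Z$ from $v$ to its first vertex $u'$ on $\Gamma$. Let $v'$ be the last vertex on $\Gamma'$ up to and including $u'$, and let $D=Z[v',u']$. If $D$ has an edge, then its interior vertices avoid both rims, $v'\notin\Gamma$, and $u'\notin\Gamma'$. So $D$ cannot lie inside a rim face, and it lies in $S$. Add the edges $vv'$ and $u'u$, omitting any whose ends coincide.

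Set $\chi=0$ on the new edges. The support of $\chi$ is still a simple dual path between two faces, so simple cycles still have $|\chi|\le1$.

Replace $Q$ by $Q'$ in $Z_0$. The result is a closed walk with $\chi\ge j-1$. Decompose it into simple cycles. At most two of them contain a new edge, so at least $j-3$ of them lie in $S$ and have $\chi=1$. Thus
$$c(Q')+c(D)\ge(j-3)\lambda_S .$$
Also $c(Q)+c(D)\le c(Z)<\lambda_S$. Subtracting gives $c(Q')-c(Q)\ge(j-4)\lambda_S$. Therefore
$$g(Q')-g(Q)\ge2(j-4)\lambda_S-j\lambda_S=(j-8)\lambda_S>0 .\qquad∎$$

### 6.3 Proof of Theorem 2

Let $H_0$ consist of the edges of $H$ that lie neither in a segment nor in $\pi$, with weights $c$. Call the rim vertices, and the endpoints in $H$ of the edges of $\pi$ outside segments, *terminals*. There are $O(n/K)$ terminals.

Prepare $H_0$ and divide it with parameter $r$. If a piece has a terminal as a non-boundary vertex, keep its arcs explicitly. Replace every other piece by $E(R)$, as in Step 2 of Proposition 10 with $\varphi_R=0$.

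Add all shortcuts, and both darts of each edge of $\pi$ outside the segments, with weights $c-\lambda\chi$. This gives a Monge graph $E_\lambda$ of size
$$O(n\log r/r^{1/4}+rn/K)=O(n\log r/\Lambda^{10}).$$
Only explicit arcs depend on $\lambda$. The whole construction takes $O(n)$ time if $C\le2^q$, by Lemmas 8 and 9, and $O(n\log r)$ time otherwise.

Let $\lambda_{\max}=\min(nC,\min_S\lambda_S)$, which is at least $\lambda^*$. For $0\le\lambda\le\lambda_{\max}$, we claim that $E_\lambda$ has a negative cycle exactly when $\lambda>\lambda^*$.

If $\Omega=(nC)^{O(1)}$ is large enough, a negative simple cycle of $E_\lambda$ involves no artificial dart. It then expands to a negative closed walk of $H$, so $\lambda>\lambda^*$.

Conversely, suppose $\lambda>\lambda^*$. Then $\lambda^*<\lambda_S$ for every segment. Let $Z$ be a simple cycle with $\chi(Z)=1$ and $c(Z)=\lambda^*$. Cut it into maximal paths in segments, maximal paths in $H_0$, and the remaining single darts. All cut points are terminals. Lemma 11 replaces the paths in segments by shortcuts, and the paths in $H_0$ have counterparts of no greater weight. This gives a closed walk of $E_\lambda$ of weight at most $\lambda^*-\lambda<0$.

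Binary search therefore finds $\lambda^*$ with $O(\Lambda)$ calls to Theorem 4. By (3), these take $O(n)$ time in total.

By (D), a maximum flow is obtained from a feasible potential for $c-\lambda^*\chi$ on $H$. If $C\le2^q$, this is case (B) of Proposition 10.

Otherwise use the general reduction in that proposition. Each component of a subproblem is a connected subgraph of the subdivided $H$. In its dual, $\chi$ is a unit flow between the faces containing $s$ and $t$, or a circulation if these faces coincide. In the second case, take $f=0$. In the first case, a flow $f$ of value $\lambda^*$ that respects the capacities exists by (D). We find it with [BK] after feeding the source through a new edge of capacity $\lambda^*$.

In both cases $f-\lambda^*\chi$ is a circulation, and its potential is feasible. The subproblems take $O(n\log r)$ time in total. Since $\log r=O(\log\log C)$ for $C>2^q$, the theorem follows. ∎
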